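\documentclass[a4paper,12pt]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbf C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\DDD}{\mathbb D}
\newcommand{\D}{\mathrm D}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\rmL}{\mathrm L}
\newcommand{\rmC}{\mathrm C}
\newcommand{\rmW}{\mathrm W}
\newcommand{\step}[1]{\smallskip\noindent\underline{\emph{#1}}\ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
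\newtheorem{exam}[thm]{Example}

\title{Compactness via local coarse-graining for reaction-diffusion systems with arbitrary rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complex balanced reaction-diffusion systems of mass-action type with distinct diffusion coefficients. We prove that all renormalized solutions have half a time derivative in $\rmL^1$, with a bound that does not depend on the rate constants. Without diffusion, the length of every trajectory is bounded independently of the rates. As a consequence, we pass to the fast-reaction limit for every network, in every space dimension, and for any number of time scales. No assumption on boundary equilibria is needed. The main tool is a nonlinear coarse-graining map that is uniformly close to the identity and is constant along each reaction wherever this reaction is almost equilibrated.
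\end{abstract}

\section{Introduction}

If $I$ species diffuse in a bounded domain $\Omega$ and react according to the mass-action law, their concentrations $c=(c_1,\dots,c_I)$ solve
\begin{equation}\label{eq:RDS}
 \partial_t c=\DDD\Delta c+R(c),\qquad R(c)=\sum_r k_r\,c^{y_r}\,(y_r'-y_r),
\end{equation}
with no-flux boundary conditions. Here $\DDD=\mathrm{diag}(d_i)$ with $d_i>0$, and the reaction $r$ turns the complex $y_r\in\mathbb N_0^I$ into the complex $y_r'$. We assume that there is a positive complex balanced equilibrium $w$, which covers all systems with detailed balance.

The rate constants $k_r$ often differ by many orders of magnitude. It is then customary to replace the fast reactions by their equilibrium conditions. Let $\cZ$ be the set of states in which all fast reactions are equilibrated, and let $M$ be a matrix whose kernel is spanned by the fast reaction vectors. The formal limit of \eqref{eq:RDS} is the cross-diffusion system
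\begin{equation}\label{eq:Limit}
 \partial_t Mc=\Delta M\DDD c+MR^S(c)\qquad\text{and}\qquad c\in\cZ,
\end{equation}
where $R^S$ contains the slow reactions. The problem is to justify this limit for a general network, and the central difficulty is the strong compactness of the solutions.

The limit was established in \cite{BoH03} for a reversible reaction between two species and in \cite{BPR12} for $X_1+X_2\rightleftharpoons X_3$ with distinct diffusion coefficients. We refer to \cite{DDJ20} for an extension with cross-diffusion, to \cite{Ste21} for a linear system, and to \cite{TaT23,HTT26} for enzyme and bulk-surface reactions. General networks have been studied in the ODE case. The results in \cite{Bot03,DLZ18} use positivity of the solutions or linear independence of the fast reactions. These restrictions were removed in \cite{MPS21}, which treats detailed balance with two time scales under the \emph{unique fast-equilibrium condition} (UFEC). This condition asks that $M$ is injective on $\cZ$. It fails for catalytic and autocatalytic reactions, and even for the reversible enzyme mechanism, see Example \ref{ex:Networks}. To our knowledge, compactness for general networks has remained open.

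Our starting point is the method of Mielke and Stephan \cite{MiS20} for linear fast-slow reaction systems. They extract two complementary estimates from the dissipation. Testing only with potentials that are invisible to the fast reactions controls the time derivative of the coarse-grained state $Mc$, while the fast part of the dissipation controls the distance of $c$ to $\cZ$. Together these determine $c$ if the UFEC holds, but not otherwise.

We localize this idea in the state space. At a given state $c$, consider a reaction vector $\gamma$ and its affinity $\gamma\cdot\log(c/w)$. If the affinity is not small, the flux in direction $\gamma$ is controlled by the dissipation, however large the rate is. Hence a coarse-graining map has to remove only those directions that are almost equilibrated at $c$. For each small $\theta>0$ we construct a map $\Phi$ of the positive orthant with
\begin{equation}\label{eq:I.Phi}
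 \e^{-2\theta}c_k\le\Phi_k(c)\le\e^{2\theta}c_k\qquad\text{and}\qquad
 \D\Phi(c)\gamma=0\ \text{ if }\ |\gamma\cdot\log(c/w)|<\eta\theta,
\end{equation}
where $\eta>0$ depends only on the complexes. The time derivative of $\Phi(c)$ is controlled as that of $Mc$ is, but $\Phi(c)$ determines $c$ up to a relative error of order $\theta$. The difficulty is to obtain \eqref{eq:I.Phi} uniformly up to the boundary of the orthant, with second derivatives that are dominated by those of the entropy.

\medskip
We obtain the following results. Theorem \ref{th:Time} states that every renormalized solution of \eqref{eq:RDS} satisfies
\[
 \int_0^{T-\tau}\|c(t{+}\tau)-c(t)\|_{\rmL^1(\Omega)}\dd t\le C\sqrt\tau
\]
with $C$ \emph{independent of the rate constants}. Theorem \ref{th:Limit} deduces that, for an arbitrary scaling of the rates, subsequences converge strongly to global solutions of \eqref{eq:Limit}. The slow reaction term is understood as a principal value if it is not integrable. In the case of two time scales, Theorem \ref{th:Classical} shows that the whole family converges as long as \eqref{eq:Limit} has a positive classical solution, also for ill-prepared initial data. For the ODE $\dot c=R(c)$, Theorem \ref{th:Length} bounds the length of a trajectory by its mass and the dissipated entropy, again independently of the rates.

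Several ideas come from elsewhere. The proof of persistence in \cite{Ope26} uses piecewise affine functions whose active slopes obey a discontinuous tolerance, and constructs them by induction on the dimension and finite gluing. We adopt this scheme and the type of tolerance. The slopes in \cite{Ope26} approximate $\log c$ on a large box, up to a fixed fraction of its logarithmic size. For \eqref{eq:I.Phi} we need a small absolute error on the whole orthant, which requires a different covering lemma. Euclidean relatives of $\Phi$ and of the length bound occur in the theory of products of orthogonal projections, see \cite{KKM09,KKM11,GuT19}. The proof of Theorem \ref{th:Classical} adapts the adjusted relative entropy of \cite{Fis17}.

Section \ref{se:Network} introduces the setting. In Section \ref{se:Local} we construct $\Phi$ and treat the ODE. Section \ref{se:Main} contains the main theorems and their proofs, and Appendix \ref{se:App} collects elementary facts on complex balance.

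\section{Reaction networks with arbitrary rates}\label{se:Network}

We write $\bC={[0,\infty[}^I$ and $\bC_+={]0,\infty[}^I$. For vectors of concentrations or potentials, $|\cdot|$ is the $\ell^1$ norm and $|\cdot|_\infty$ is the maximum norm. Products, quotients, $\exp$, and $\log$ act componentwise.

\subsection{Assumptions on the network}

We fix a finite set $\cY\subset\mathbb N_0^I$ with at least two elements that contains all complexes, and we set
\[
 \Gamma:=\{\,y-\tilde y\mid y,\tilde y\in\cY,\ y\ne\tilde y\,\}\subset\Z^I .
\]
The rates $k_r\ge0$ satisfy the \emph{complex-balance condition} \cite{HoJ72} for $w\in\bC_+$ if
\begin{equation}\label{eq:CBC}
 \text{(CBC)}\qquad \forall\,y\in\cY:\quad\sum_{r:\,y_r=y}\kappa_r=\sum_{r:\,y_r'=y}\kappa_r,\qquad\text{where }\kappa_r:=k_rw^{y_r}.
\end{equation}
With $H(c|v)=\sum_i\big(c_i\log(c_i/v_i)-c_i+v_i\big)$, the entropy density, its derivative, and its Legendre transform are
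\[
 h(c)=H(c|w),\qquad \mu(c)=\log(c/w),\qquad h^*(\xi)=\sum\nolimits_i w_i(\e^{\xi_i}-1).
\]
The entropy production is $P(c)=-\sum_i\mu_i(c)R_i(c)$. If $c_i=0$, then $R_i(c)\ge0$, and the $i$th summand is defined as $0$ for $R_i(c)=0$ and as $\infty$ otherwise. The following lemma is proved in Appendix \ref{se:App}. Part (a) is a version of the embedding into toric differential inclusions in \cite{Cra19}.

\begin{lem}[Consequences of complex balance]\label{le:CBC}
Assume \eqref{eq:CBC}.
\begin{enumerate}
\item[(a)] For each $c\in\bC_+$ there are numbers $j_\gamma\ge0$, which vanish unless $\gamma\cdot\mu(c)>0$, such that $R(c)=-\sum_{\gamma\in\Gamma}j_\gamma\gamma$. In particular, $P(c)=\sum_\gamma j_\gamma\,\gamma\cdot\mu(c)$.
\item[(b)] For $\sigma\searrow0$ we have $P(c+\sigma z)\le P(c)+O(\sigma|\log\sigma|)$, uniformly for $z\in[1,2]^I$ and for $c$ in bounded subsets of $\bC$. The error term depends on the rates and on $w$.
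\item[(c)] For all $c\in\bC$ we have $P(c)\ge\sum_r\kappa_r\big((c/w)^{y_r/2}-(c/w)^{y_r'/2}\big)^2$.
\end{enumerate}
\end{lem}

\subsection{Renormalized solutions}

Let $\Omega\subset\R^N$ be a bounded and connected Lipschitz domain and $\Omega_T={]0,T[}\times\Omega$. We set
\[
 \cE(c)=\int_\Omega h(c)\dd x\qquad\text{and}\qquad \cD=\sum\nolimits_i4d_i|\nabla\sqrt{c_i}|^2+P(c).
\]

\begin{defi}[Renormalized solution \cite{Fis15}]
A function $c\in\rmL^\infty(0,T;\rmL^1(\Omega;\bC))$ with $\sqrt{c_i}\in\rmL^2(0,T;\mathrm H^1(\Omega))$ is a \emph{renormalized solution} of \eqref{eq:RDS} with $c(0)=c_0$ if the following holds. For all $f\in\rmC^\infty(\bC)$ with compactly supported derivative, all $\zeta\in\rmC^\infty(\overline{\Omega_T})$, and a.a.\ $t$ we have
\begin{equation}\label{eq:Renorm}
 \Big[\int_\Omega f(c)\zeta\dd x\Big]_0^t=\int_0^t\!\!\int_\Omega\big(f(c)\partial_t\zeta-J_f\cdot\nabla\zeta+g_f\,\zeta\big),
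\end{equation}
where $J_f=\sum_id_i\partial_if(c)\nabla c_i$ and $g_f=\D f(c)\cdot R(c)-\sum_{i,j}d_i\partial_i\partial_jf(c)\nabla c_i\cdot\nabla c_j$.
\end{defi}

By density, \eqref{eq:Renorm} extends to $\zeta\in\rmC^1(\overline{\Omega_T})$. Classical and weak solutions are renormalized solutions, see \cite[Thm.\,4]{Fis17}. We use the following known result.

\begin{thm}[{\cite[Thm.\,1]{Fis15}, \cite[Prop.\,5]{Fis17}, \cite[Thm.\,2.1]{FeT18}}]
Assume \eqref{eq:CBC} and $\cE(c_0)<\infty$. Then a global renormalized solution exists. Every renormalized solution satisfies
\begin{equation}\label{eq:Entropy}
 \cE(c(t))+\int_s^t\!\!\int_\Omega\cD\ \le\ \cE(c(s))
\end{equation}
for $s=0$ as well as for a.a.\ $s>0$, and for a.a.\ $t>s$.
\end{thm}

\subsection{The limit equation and boundary equilibria}\label{su:LimitEqn}

For the limit passage we consider a sequence $\eps\to0$ and assume:
\begin{subequations}\label{eq:Ass}
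\begin{align}
 &\text{the rates $k^\eps$ satisfy the CBC for $w^\eps$, and } w^\eps\to w^0\in\bC_+;\\
 &k_r^\eps\to k_r^0\in[0,\infty]\ \text{ for all }r.
\end{align}
\end{subequations}
The second condition always holds along a subsequence. We call $r$ \emph{fast} if $k_r^0=\infty$ and \emph{slow} otherwise. No relation between the fast rates is imposed beyond the CBC. The objects in \eqref{eq:Limit} are given by
\begin{align*}
 &\ker M=\mathrm{span}\{\,y_r'-y_r\mid r\text{ fast}\,\},\qquad R^S(c)=\sum\nolimits_{r\text{ slow}}k_r^0\,c^{y_r}(y_r'-y_r),\\
 &\cZ=\{\,c\in\bC\mid (c/w^0)^{y_r}=(c/w^0)^{y_r'}\text{ for all fast }r\,\}.
\end{align*}
As in \cite{MiS20}, we write $\Xi=(\ker M)^\perp$ for the space of potentials that do not see the fast reactions.

\begin{exam}\label{ex:Networks}
In the following networks all rates equal $1/\eps$ and $w=(1,\dots,1)$.
\begin{enumerate}
\item[(a)] For $X_1+X_2\rightleftharpoons2X_2$ we have $Mc=c_1+c_2$ and $\cZ=\{c_1=c_2\}\cup\{c_2=0\}$. Each positive value of $Mc$ has two preimages in $\cZ$.
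\item[(b)] For the enzyme mechanism $X_1+X_3\rightleftharpoons X_4\rightleftharpoons X_2+X_3$, all states $(a,1{-}a,0,0)$ with $a\in[0,1]$ lie in $\cZ$ and have the same image under $M$. Hence estimates on $Mc$ and on the distance to $\cZ$ cannot exclude rapid oscillations along this segment.
\item[(c)] For $X_1+X_3\rightleftharpoons X_2+X_3$ and the initial state $(1,0,a\eps)$ with $a\ge0$ we find $c_1(t)=(1+\e^{-2at})/2$. The limit depends on $a$, although its initial state does not. Thus a general convergence theorem has to allow for subsequences.
\end{enumerate}
\end{exam}

\section{Local coarse-graining}\label{se:Local}

We first replace the entropy by a piecewise affine function whose slopes are close to $\mu(c)$ and are exactly orthogonal to the almost equilibrated reactions. The map $\Phi$ is then obtained by regularizing and tilting this function. Near a state $m$ the dual entropy is approximately quadratic with weights $m_i$, and the ratios of these weights are unbounded. The first subsection deals with this degeneracy.

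\subsection{A covering lemma that is uniform in the weights}

A \emph{periodic family} in dimension $n$ consists of a set $\Lambda=\Lambda_0+\Z^n$, with $\Lambda_0\subset\R^n$ finite and nonempty, and of functions $a_\lambda:{[0,\infty[}^n\to\R$ for $\lambda\in\Lambda$. We require that $a_\lambda$ is Lipschitz continuous, positively 1-homogeneous, and depends only on the class of $\lambda$ modulo $\Z^n$. For $m\in{]0,\infty[}^n$ and $z\in\R^n$ we set
\[
 J(\lambda)=\frac12\sum\nolimits_im_i(z_i-\lambda_i)^2+a_\lambda(m).
\]
For $0<\delta\le1/2$ we call $\lambda\in\Lambda$ \emph{$\delta$-stable for $(m,z)$} if
\[
 J(\lambda)\le J(\lambda')+\delta\sum\nolimits_im_i|\lambda_i'-\lambda_i|\qquad\text{for all }\lambda'\in\Lambda\text{ with }|\lambda'-\lambda|_\infty\le2.
\]
This notion is invariant under scaling of $m$. Taking $\lambda'=\lambda\pm e_i$ shows that a stable point satisfies $|z-\lambda|_\infty\le1$. Hence, for $|m|=1$ it also satisfies
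\begin{equation}\label{eq:AlmostMin}
 J(\lambda)\le J(\lambda')+2\delta\qquad\text{for all }\lambda'\in\Lambda\text{ with }|z-\lambda'|_\infty\le1.
\end{equation}

\begin{lem}[Weighted covering]\label{le:Cover}
Let $g:\R^n\to{]0,1]}$ be any $\Z^n$-periodic function, not necessarily continuous. Then there are a periodic family and $\delta\in{]0,1/2]}$ such that for all $m\in{]0,\infty[}^n$ and $z\in\R^n$
\begin{equation}\label{eq:Cover}
 \lambda\text{ is $\delta$-stable for }(m,z)\quad\Longrightarrow\quad|z-\lambda|_\infty<g(\lambda).
\end{equation}
\end{lem}

\begin{proof}
We use induction on $n$. For $n=0$ we take the single point with $a=0$. Let $n\ge1$. It suffices to consider $m$ in the simplex $\Sigma=\{m\in{[0,\infty[}^n\mid|m|=1\}$.

\step{Step 1. A family for weights near a given point.}
Fix $\bar m\in\Sigma$. Let $B\neq\emptyset$ be its support and $S$ the complement of $B$, and write $\lambda=(p,q)\in\R^B\times\R^S$. For each $p$ we apply the induction hypothesis to $g(p,\cdot)$. This gives $\Lambda^p$, $a^p_q$, and $\delta^p$, which we choose to depend only on $p$ modulo $\Z^B$. Define
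\[
 Q(x)=\frac12\sum_{i\in B}\bar m_ix_i^2\qquad\text{and}\qquad \rho(p)=\frac12\,\min_{i\in B}\bar m_i\ \min_{q\in\Lambda^p}g(p,q)^2.
\]
We have $\rho(p)>0$, because $\Lambda^p$ is finite modulo $\Z^S$. Moreover,
\begin{equation}\label{eq:Ellipsoid}
 Q(x-p)<\rho(p)\quad\Longrightarrow\quad|x-p|_\infty<g(p,q)\le1\ \text{ for all }q\in\Lambda^p.
\end{equation}
The open ellipsoids in \eqref{eq:Ellipsoid} cover the compact torus $\R^B/\Z^B$. Hence there are a periodic set $\Lambda_B$, finite modulo $\Z^B$, and $\beta>0$ such that
\begin{equation}\label{eq:beta}
 \min_{p\in\Lambda_B}\big(Q(x-p)-\rho(p)\big)\le-\beta\qquad\text{for all }x\in\R^B.
\end{equation}
We define a periodic family by
\[
 \bar\Lambda=\{\,(p,q)\mid p\in\Lambda_B,\ q\in\Lambda^p\,\},\qquad \bar a_{(p,q)}(m)=-\rho(p)|m|+a_q^p(m_S).
\]
Let $A$ be a common Lipschitz constant of the finitely many functions $a^p_q$ that occur here. We choose $\bar\delta>0$ with $\bar\delta\le\beta/4$ and $\bar\delta\le\delta^p$ for all $p\in\Lambda_B$, and $\bar r>0$ with $2\bar r(1{+}2A)<\beta/2$.

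\step{Step 2. This family satisfies \eqref{eq:Cover} if $|m-\bar m|<2\bar r$.}
Let $(p,q)$ be $\bar\delta$-stable for $(m,z)$. Varying only $q$ shows that $q$ is $\delta^p$-stable for $(m_S,z_S)$. Therefore $|z_S-q|_\infty<g(p,q)$.

For every $\lambda'=(p',q')\in\bar\Lambda$ with $|z-\lambda'|_\infty\le1$ we have
\begin{equation}\label{eq:Freeze}
 \big|J(\lambda')-\big(Q(z_B-p')-\rho(p')\big)\big|\le(\tfrac12+A)\,|m-\bar m|.
\end{equation}
Let $p'$ attain the minimum in \eqref{eq:beta} for $x=z_B$. Then $|z_B-p'|_\infty<1$, and by periodicity there is $q'\in\Lambda^{p'}$ with $|z_S-q'|_\infty\le1$. We combine \eqref{eq:AlmostMin} with \eqref{eq:Freeze} for both $(p,q)$ and $(p',q')$ and find
\[
 Q(z_B-p)-\rho(p)\le-\beta+(1{+}2A)|m-\bar m|+2\bar\delta<0.
\]
Now \eqref{eq:Ellipsoid} gives $|z_B-p|_\infty<g(p,q)$, which proves the claim.

\step{Step 3. Gluing.}
We cover $\Sigma$ by finitely many balls $\{|m-\bar m^l|<\bar r_l\}$ with associated data $\bar\Lambda^l$, $\bar a^l_\lambda$, and $\bar\delta_l$. Let $A'$ be a bound for all $|\bar a_\lambda^l|$ on $\Sigma$, and choose $K>(2A'{+}2)/\min_l\bar r_l$. We set $\Lambda=\bigcup_l\bar\Lambda^l$, $\delta=\min_l\bar\delta_l$, and
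\[
 a_\lambda(m)=\min_{l:\ \lambda\in\bar\Lambda^l}\big(\bar a_\lambda^l(m)+K\pi_l(m)\big),\qquad
 \pi_l(m)=\max\big\{0,\ \big|m-|m|\bar m^l\big|-\bar r_l|m|\big\}.
\]
This is again a periodic family. Let $\lambda$ be $\delta$-stable for $(m,z)$ with $|m|=1$, and let $l$ attain the minimum in $a_\lambda(m)$. Denoting by $J^l$ the functional of the $l$th family, we have $J\le J^l+K\pi_l(m)$ on $\bar\Lambda^l$ with equality at $\lambda$. Hence $\lambda$ is $\bar\delta_l$-stable within the $l$th family.

Next we choose $l'$ with $\pi_{l'}(m)=0$ and $\lambda'\in\bar\Lambda^{l'}$ with $|z-\lambda'|_\infty\le1$. Then \eqref{eq:AlmostMin} yields
\[
 K\pi_l(m)-A'\le J(\lambda)\le J(\lambda')+1\le A'+2.
\]
Thus $\pi_l(m)<\bar r_l$, which means $|m-\bar m^l|<2\bar r_l$. Step 2 now gives \eqref{eq:Cover}.
\end{proof}

\subsection{The coarse-grained dual entropy}

For the rest of this section, $\eta$, $\theta_0\in{]0,1/2]}$, and $C$ denote positive constants that depend only on $\Gamma$. We will decrease $\theta_0$ finitely many times.

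\begin{prop}[Coarse-grained dual entropy]\label{pr:G}
For all $w\in\bC_+$ and $\theta\in{]0,\theta_0]}$ there is a convex function $G:\R^I\to\R$ with
\begin{equation}\label{eq:G1}
 |G(\xi)-h^*(\xi)|\le C\theta^2|w\e^\xi|\qquad\text{for all }\xi\in\R^I,
\end{equation}
such that every $c\in\partial G(\xi)$ lies in $\bC_+$ and satisfies
\begin{equation}\label{eq:G2}
 |\mu(c)-\xi|_\infty\le\theta\qquad\text{and}\qquad
 \gamma\cdot\mu(c)\ge2\eta\theta\ \text{ for all }\gamma\in\Gamma\text{ with }\gamma\cdot\xi>0.
\end{equation}
\end{prop}

\begin{proof}
\step{Step 1. Choice of the tolerance.}
Let $b_\gamma(\lambda)=\mathrm{dist}(\gamma\cdot\lambda,\Z)$ if $\gamma\cdot\lambda\notin\Z$, and $b_\gamma(\lambda)=1$ otherwise. This function is positive, and it is periodic because $\gamma\in\Z^I$. Moreover, $\gamma\cdot\lambda>0$ implies $\gamma\cdot\lambda\ge b_\gamma(\lambda)$. We apply Lemma \ref{le:Cover} with $n=I$ and the function $g$ below, and then define $\eta$:
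\[
 g(\lambda)=\min_{\gamma\in\Gamma}\frac{b_\gamma(\lambda)}{4|\gamma|},\qquad\quad
 \eta=\frac14\min_{\lambda\in\Lambda}\,\min_{\gamma\in\Gamma}b_\gamma(\lambda)>0.
\]
Let $A$ be a common Lipschitz constant of the $a_\lambda$. We require $2(1{+}A)\theta_0\le\delta$, which implies $A\theta_0^2\le1/2$.

\step{Step 2. A piecewise affine entropy.}
For $c\in\bC_+$ we set
\[
 F(c)=\max_{\lambda\in\Lambda}\Big(\theta\lambda\cdot c-h^*(\theta\lambda)-\theta^2a_\lambda(w\e^{\theta\lambda})\Big).
\]
The bracket is at most $\theta\lambda\cdot c-\frac12|w\e^{\theta\lambda}|+|w|$, which tends to $-\infty$ for $|\lambda|\to\infty$, locally uniformly in $c\in\bC_+$. Hence $F$ is locally a maximum of finitely many affine functions, and $\partial F(c)$ is the convex hull of the vectors $\theta\lambda$ with maximizing $\lambda$.

Let $\lambda$ be a maximizer. Put $m=w\e^{\theta\lambda}$ and define $s\in\R^I$ by $c_i=m_i(1+\theta s_i)$. Comparing $\lambda$ with $\lambda+\nu\in\Lambda$ gives
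\[
 a_\lambda(m)\le a_{\lambda+\nu}(m\e^{\theta\nu})+\sum\nolimits_im_i\Big(\frac{\e^{\theta\nu_i}-1-\theta\nu_i}{\theta^2}-\nu_is_i\Big).
\]
For $|\nu|_\infty\le2$ we have $|\e^{\theta\nu_i}-1|\le2\theta|\nu_i|$, and the fraction is at most $\frac12\nu_i^2+2\theta|\nu_i|$. Therefore
\[
 a_\lambda(m)\le a_{\lambda+\nu}(m)+\sum\nolimits_im_i\big(\tfrac12\nu_i^2-\nu_is_i+\delta|\nu_i|\big).
\]
This says exactly that $\lambda$ is $\delta$-stable for $(m,\lambda+s)$. We conclude $|s|_\infty<g(\lambda)\le1/4$ and
\[
 |\mu(c)-\theta\lambda|_\infty=|\log(1+\theta s)|_\infty\le2\theta g(\lambda)\le\theta.
\]
If $\gamma\cdot\lambda>0$, this gives $\gamma\cdot\mu(c)\ge\theta b_\gamma(\lambda)-2\theta|\gamma|g(\lambda)\ge\theta b_\gamma(\lambda)/2\ge2\eta\theta$. A convex combination $\xi$ of maximizing slopes can satisfy $\gamma\cdot\xi>0$ only if one of these slopes does. Hence \eqref{eq:G2} holds whenever $\xi\in\partial F(c)$.

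\step{Step 3. Legendre transform.}
Let $G(\xi)=\sup_{c\in\bC_+}(\xi\cdot c-F(c))$. By Step 2, the function $\xi\cdot c-F(c)$ is strictly increasing in $c_i$ where $\mu_i(c)<\xi_i-\theta$, and strictly decreasing where $\mu_i(c)>\xi_i+\theta$. For $\xi$ in a bounded set, the supremum can thus be restricted to a fixed compact box in $\bC_+$. Consequently, $G$ is finite and $\partial G(\xi)$ is the set of maximizers, namely $\{c\in\bC_+\mid\xi\in\partial F(c)\}$. This proves \eqref{eq:G2}.

For such $c$, and for $\lambda$ and $m$ as in Step 2, we have
\[
 G(\xi)-h^*(\xi)=\big(h^*(\theta\lambda)-\theta\lambda\cdot c\big)-\big(h^*(\xi)-\xi\cdot c\big)+\theta^2a_\lambda(m).
\]
The function $\xi'\mapsto h^*(\xi')-\xi'\cdot c$ is minimal at $\mu(c)$, and it exceeds its minimum by at most $\theta^2|c|$ if $|\xi'-\mu(c)|_\infty\le\theta$. Since $|c|$ and $|m|$ are at most $3|w\e^\xi|$, we obtain \eqref{eq:G1}.
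\end{proof}

\subsection{The coarse-graining map}

The function $F$ cannot be used in the presence of diffusion, because its Hessian is a measure. The margin $2\eta\theta$ in \eqref{eq:G2} allows us to regularize it without losing the exact orthogonality.

\begin{thm}[Local coarse-graining]\label{th:Phi}
For all $w\in\bC_+$ and $\theta\in{]0,\theta_0]}$ there is a map $\Phi\in\rmC^{1,1}_{\mathrm{loc}}(\bC_+;\bC_+)$ with the following properties:
\begin{enumerate}
\item[(i)] $\e^{-2\theta}c_k\le\Phi_k(c)\le\e^{2\theta}c_k$ for all $k$;
\item[(ii)] $\D\Phi(c)\gamma=0$ for all $\gamma\in\Gamma$ with $|\gamma\cdot\mu(c)|<\eta\theta$;
\item[(iii)] $|\partial_i\Phi(c)|\le C$ everywhere, and $\sqrt{c_ic_j}\,|\partial_i\partial_j\Phi(c)|\le C/\theta$ almost everywhere.
\end{enumerate}
For all rates that satisfy the CBC for $w$, we have
\begin{equation}\label{eq:PhiR}
 |\D\Phi(c)R(c)|\le\frac C\theta\,P(c)\qquad\text{on }\bC_+.
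\end{equation}
\end{thm}

\begin{proof}
Let $\alpha=\eta/(8\max_\Gamma|\gamma|)$ and define
\[
 G_0=(1{-}\alpha)G+\alpha h^*\qquad\text{and}\qquad G_k(\xi)=G_0(\xi)+\alpha\theta\,w_k\e^{\xi_k}\quad\text{for }k=1,\dots,I.
\]
These functions are strictly convex. For small $\theta_0$, estimate \eqref{eq:G1} bounds them from below by $\frac12|w\e^\xi|-|w|$. Hence, for $c\in\bC_+$ and $k=0,\dots,I$, the supremum $F_k(c)=\sup_\xi(\xi\cdot c-G_k(\xi))$ is attained at a unique point $\xi^k(c)$, and $\D F_k=\xi^k$.

\step{Step 1. First derivatives of $F_k$.}
For $\xi=\xi^k(c)$ there is $c'\in\partial G(\xi)$ with
\[
 c_i=(1{-}\alpha)c_i'+\alpha(1+\theta\delta_{ik})\,w_i\e^{\xi_i}\qquad\text{for }i=1,\dots,I.
\]
By \eqref{eq:G2} we have $w_i\e^{\xi_i}/c_i'\in[\e^{-\theta},\e^\theta]$. This gives $|c_i/c_i'-1|\le4\alpha\theta$, and so $|\mu(c)-\mu(c')|_\infty\le8\alpha\theta$. Using \eqref{eq:G2} for $c'$, the symmetry $\Gamma=-\Gamma$, and the choice of $\alpha$, we obtain
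\begin{equation}\label{eq:xi}
 |\xi^k(c)-\mu(c)|_\infty\le2\theta\qquad\text{and}\qquad\gamma\cdot\xi^k(c)=0\ \text{ if }\ |\gamma\cdot\mu(c)|<\eta\theta.
\end{equation}

\step{Step 2. Second derivatives of $F_k$.}
Since $G_k-\alpha h^*$ is convex, the points $\xi=\xi^k(c)$ and $\tilde\xi=\xi^k(\tilde c)$ satisfy
\[
 (\xi-\tilde\xi)\cdot(c-\tilde c)\ge\alpha\sum\nolimits_iw_i(\e^{\xi_i}-\e^{\tilde\xi_i})(\xi_i-\tilde\xi_i).
\]
Together with \eqref{eq:xi}, this shows that $\xi^k$ is locally Lipschitz continuous. At points of differentiability, the matrix $\mathbb H=\D^2F_k(c)$ satisfies $z\cdot\mathbb Hz\ge\frac\alpha3\sum_ic_i(\mathbb Hz)_i^2$ for all $z$. The Cauchy--Schwarz inequality then yields $0\le z\cdot\mathbb Hz\le\frac3\alpha\sum_iz_i^2/c_i$. Hence $\sqrt{c_ic_j}\,|\mathbb H_{ij}|\le3/\alpha$.

\step{Step 3. Definition of $\Phi$.}
We set
\[
 \Phi_k=\frac{F_0-F_k}{\alpha\theta}\qquad\text{for }k=1,\dots,I.
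\]
Inserting each of the maximizers $\xi^0$ and $\xi^k$ into the other problem gives $w_k\exp(\xi^k_k)\le\Phi_k\le w_k\exp(\xi^0_k)$. Thus (i) follows from \eqref{eq:xi}. Since $\D\Phi_k=(\xi^0-\xi^k)/(\alpha\theta)$, properties (ii) and (iii) follow from \eqref{eq:xi} and Step 2. They imply
\begin{equation}\label{eq:PhiGamma}
 |\D\Phi(c)\gamma|\le\frac C\theta\,|\gamma\cdot\mu(c)|\qquad\text{for all }\gamma\in\Gamma,
\end{equation}
and Lemma \ref{le:CBC}(a) turns this into \eqref{eq:PhiR}.
\end{proof}

By (iii), the map $\Phi$ has a Lipschitz extension to $\bC$, which still satisfies (i).

\subsection{Length of trajectories in the ODE case}

Without diffusion no second derivatives are needed. We can then use the kinks of $G$ to control the full time derivative.

\begin{thm}[Rate-independent length bound]\label{th:Length}
There is a constant $C$, depending only on $\cY$, with the following property. Let the rates $k_r\in\rmL^1(t_0,t_1)$ satisfy the CBC for a fixed $w\in\bC_+$ at almost all times, and let $c:[t_0,t_1]\to\bC_+$ solve $\dot c=R(t,c)$. Then
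\[
 \int_{t_0}^{t_1}|\dot c|\dd t\le C\big(\sqrt{\fm\,\fD}+\fD\big),
\]
where $\fm=|c(t_0)|+|c(t_1)|$ and $\fD=h(c(t_0))-h(c(t_1))$.
\end{thm}

\begin{proof}
The function $W(c)=h(c)+G(\mu(c))-h^*(\mu(c))$ is locally Lipschitz continuous on $\bC_+$. For a.a.\ $t$ and any $c'\in\partial G(\mu(c(t)))$, the chain rule for convex functions gives
\[
 \tfrac{\mathrm d}{\mathrm dt}W(c)=p\cdot\dot c\qquad\text{with }p_i=\mu_i(c)+c_i'/c_i-1.
\]
By \eqref{eq:G2} we have $|\log(c'/c)|_\infty\le\theta$, and hence $|p-\mu(c')|_\infty\le\theta^2$. Assume $\theta_0\max_\Gamma|\gamma|\le\eta$. If $\gamma\cdot\mu(c)>0$, then \eqref{eq:G2} gives $\gamma\cdot p\ge2\eta\theta-|\gamma|\theta^2\ge\eta\theta$. With Lemma \ref{le:CBC}(a) we find
\[
 \tfrac{\mathrm d}{\mathrm dt}W(c)\le-\eta\theta\sum\nolimits_\gamma j_\gamma\le-\frac{\eta\theta}{\max_\Gamma|\gamma|}\,|\dot c|.
\]
Moreover, $|W(c)-h(c)|\le C\theta^2|c|$ by \eqref{eq:G1}. Integration yields $\int|\dot c|\dd t\le C(\fD/\theta+\theta\fm)$, and minimizing over $\theta\in{]0,\theta_0]}$ gives the result.
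\end{proof}

\begin{rem}
Under detailed balance, the cosh gradient structure of \cite{MiS20,MPS21} has a dual dissipation potential $\mathcal R^*(c,\xi)$ that is a sum of nondecreasing functions of $|\gamma\cdot\xi|$. By \eqref{eq:PhiGamma} we have $\mathcal R^*(c,\pm\frac\theta C\D\Phi_k(c))\le\mathcal R^*(c,-\mu(c))$. The Young--Fenchel inequality gives
\[
 \int_0^T\big|\tfrac{\mathrm d}{\mathrm dt}\Phi_k(c)\big|\dd t\le\frac C\theta\int_0^T\big(\mathcal R(c,\dot c)+\mathcal R^*(c,-\mu(c))\big)\dd t
\]
for every absolutely continuous curve in $\bC_+$, whether or not it is a solution. By Helly's theorem and (i), bounded families of such curves with bounded dissipation functionals are precompact in $\rmL^1$. This holds without the UFEC.
\end{rem}

\section{Compactness and the fast-reaction limit}\label{se:Main}

We state the three main results in Section \ref{su:Main} and prove them in Sections \ref{su:Comp} to \ref{su:Classical}.

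\subsection{Main theorems}\label{su:Main}

For a renormalized solution we set $\fm=\int_{\Omega_T}|c|$ and $\fD=\int_{\Omega_T}\cD$. From \eqref{eq:Entropy} and $|c|\le h(c)+2|w|$ we obtain
\begin{equation}\label{eq:Apriori}
 \fD\le\cE(c_0),\qquad\fm\le T\big(\cE(c_0)+2|w||\Omega|\big),\qquad\|\nabla c\|_{\rmL^1(\Omega_T)}\le C\sqrt{\fm\,\fD}.
\end{equation}

\begin{thm}[Rate-independent time regularity]\label{th:Time}
There is a constant $C$, depending only on $\cY$, $\Omega$, and $\DDD$, with the following property. For all $w\in\bC_+$, all rates satisfying the CBC for $w$, and all renormalized solutions of \eqref{eq:RDS} with $\cE(c_0)<\infty$, we have
\[
 \int_0^{T-\tau}\|c(t{+}\tau)-c(t)\|_{\rmL^1(\Omega)}\dd t\le C\big(\sqrt{\tau\,\fm\,\fD}+\tau\,\fD\big)\qquad\text{for }0<\tau<\min\{1,T\}.
\]
In particular, for each $E>0$ the set of all such solutions with $\cE(c_0)+|w|\le E$ is precompact in $\rmL^1(\Omega_T)$.
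\end{thm}

Already for fixed rates, the entropy inequality does not give integrability of $R(c)$. We therefore formulate the limit equation with a cutoff. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on ${]{-}\infty,1]}$ and $\chi=0$ on ${[2,\infty[}$, and put
\[
 \chi_L(c)=\chi\Big(\frac{\log(1+h(c))}L\Big)\qquad\text{for }L\ge1.
\]
We write $\cE_\eps$ and $\chi^\eps_L$ if $h$ is taken relative to $w^\eps$, including the case $\eps=0$.

\begin{thm}[Fast-reaction limit for arbitrary networks]\label{th:Limit}
Assume \eqref{eq:Ass}. Let $c^\eps$ be renormalized solutions with $c_0^\eps\to c_0$ in $\rmL^1(\Omega)$ and $E:=\limsup_{\eps\to0}\cE_\eps(c_0^\eps)<\infty$. Then a subsequence converges strongly in $\rmL^1(\Omega_T)$. Every limit $c$ solves \eqref{eq:Limit} in the following sense:
\begin{enumerate}
\item[(a)] $c(t,x)\in\cZ$ almost everywhere.
\item[(b)] $\cE_0(c(t))+\int_0^t\!\int_\Omega\sum_i4d_i|\nabla\sqrt{c_i}|^2\le E$ for a.a.\ $t$.
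\item[(c)] For all $\psi\in\rmC^1(\overline{\Omega_T};\Xi)$ with $\psi(T)=0$, the following limit exists and
\[
 \int_\Omega c_0\cdot\psi(0)+\int_{\Omega_T}\!\Big(c\cdot\partial_t\psi-\sum_id_i\nabla c_i\cdot\nabla\psi_i\Big)+\lim_{L\to\infty}\int_{\Omega_T}\!\chi^0_L(c)\,R^S(c)\cdot\psi=0.
\]
\end{enumerate}
\end{thm}

If $MR^S(c)$ is integrable, then (c) is the usual weak formulation. This holds, for instance, if there are no slow reactions or if they are of order at most one. The fast reactions may have any order.

For the last result we consider two time scales:
\begin{equation}\label{eq:TwoScales}
 k^\eps=k^S+\tfrac1\eps\,k^F,\qquad\text{where $k^S$ and $k^F$ satisfy the CBC for the same }w.
\end{equation}
In this case $R^S$ and $R^F$ denote the vector fields of $k^S$ and $k^F$, which leaves $MR^S$ unchanged. We call $V$ \emph{regular} if $V\in\rmC^1(\overline{\Omega_T};\bC_+)$, its second spatial derivatives are continuous on $\overline{\Omega_T}$, and it satisfies the no-flux condition.

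\begin{thm}[Convergence to classical solutions]\label{th:Classical}
Assume \eqref{eq:TwoScales}, and let $v$ be a regular solution of \eqref{eq:Limit} on $[0,T]$. Let $c_0\in\rmC^2(\overline\Omega;\bC_+)$ satisfy the no-flux condition and $Mc_0=Mv(0)$. Then any renormalized solutions $c^\eps$ with initial datum $c_0$ satisfy
\[
 \operatorname*{ess\,sup}_{t_0<t<T}\int_\Omega H\big(c^\eps(t)\,|\,v(t)\big)\dd x\to0\qquad\text{for all }t_0\in{]0,T[}.
\]
If $c_0=v(0)$, then the left-hand side with $t_0=0$ is at most $C\eps$.
\end{thm}

\begin{rem}
Solutions of \eqref{eq:Limit} are not unique in general, see Example \ref{ex:Networks}(c). We do not claim that the limit of positive solutions avoids the boundary part of $\cZ$ after the regular solution has ceased to exist. Theorem \ref{th:Time} allows components of $w^\eps$ to tend to $0$ if the initial entropies stay bounded, but we identify the limit equation only for $w^0\in\bC_+$.
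\end{rem}

\subsection{Time regularity and compactness}\label{su:Comp}

\begin{proof}[Proof of Theorem \ref{th:Time}]
Fix $\theta\in{]0,\theta_0]}$, the map $\Phi$ from Theorem \ref{th:Phi}, and an index $k$.

\step{Step 1. Admissible renormalizations.}
For $K\ge1$ let $f(c)=\chi(|\Phi(c)|/K)\,\Phi_k(c)$. On $\bC_+$ we have
\begin{equation}\label{eq:fBounds}
 |\partial_if|\le C,\qquad\sqrt{c_ic_j}\,|\partial_i\partial_jf|\le\frac C\theta,\qquad|\D f\cdot R|\le\frac C\theta P,
\end{equation}
with $C$ independent of $K$. Indeed, $f$ is the composition of $\Phi$ with a function whose first and second derivatives are of order $1$ and $1/K$, and $\sqrt{c_ic_j}\le|c|\le6K$ on the support of $f$.

Let $\varrho$ be a smooth probability density supported in $[1,2]^I$, and set $f_\sigma(c)=\int f(c+\sigma z)\varrho(z)\dd z$. This function is smooth on $\bC$, has compact support, and satisfies the first two bounds in \eqref{eq:fBounds}. We write $R(c)=R(c+\sigma z)+O(\sigma)$ and use Lemma \ref{le:CBC}(b) to obtain
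\[
 |\D f_\sigma(c)\cdot R(c)|\le\frac C\theta P(c)+\omega(\sigma)\qquad\text{on }\bC,
\]
where $\omega(\sigma)\to0$ for $\sigma\to0$. The function $\omega$ may depend on all data, including the rates. Using $\nabla c_i=2\sqrt{c_i}\,\nabla\sqrt{c_i}$, we see that $u=f_\sigma(c)$ and the terms in \eqref{eq:Renorm} satisfy
\begin{equation}\label{eq:uBounds}
 \int_{\Omega_T}\big(|\nabla u|+|J_{f_\sigma}|\big)\le C\sqrt{\fm\,\fD}\qquad\text{and}\qquad\int_{\Omega_T}|g_{f_\sigma}|\le\frac C\theta\,\fD+|\Omega_T|\,\omega(\sigma).
\end{equation}

\step{Step 2. Averaging in space.}
Let $\ell=\sqrt\tau$. We take a smooth nonnegative partition of unity $(\zeta_j)$ on $\R^N$ with $\sum_j|\nabla\zeta_j|\le C/\ell$, subordinate to balls $B_j$ of radius $\ell$ with bounded overlap. Then
\begin{equation}\label{eq:Interpol}
 \|U\|_{\rmL^1(\Omega)}\le\sum_j\Big|\int_\Omega\zeta_jU\dd x\Big|+C\ell\,\|\nabla U\|_{\rmL^1(\Omega)}\qquad\text{for }U\in\rmW^{1,1}(\Omega).
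\end{equation}
To see this, extend $U$ so that $\|\nabla U\|_{\rmL^1(\R^N)}\le C\|\nabla U\|_{\rmL^1(\Omega)}$, and let $U_j$ be its mean over $B_j$. We have $\int_\Omega\zeta_j|U|\le|\int_\Omega\zeta_jU|+2\int_{B_j}|U-U_j|$, and Poincar\'e's inequality gives \eqref{eq:Interpol}.

We apply this to $U=u(t{+}\tau)-u(t)$. Testing \eqref{eq:Renorm} with $\zeta_j$ yields, for a.a.\ $t$,
\[
 \sum_j\Big|\int_\Omega\zeta_jU\dd x\Big|\le\int_t^{t+\tau}\!\!\int_\Omega\Big(\frac C\ell\,|J_{f_\sigma}|+|g_{f_\sigma}|\Big).
\]
We integrate over $t$ and use \eqref{eq:uBounds} to find
\[
 \int_0^{T-\tau}\|u(t{+}\tau)-u(t)\|_{\rmL^1(\Omega)}\dd t\le C\sqrt{\tau\,\fm\,\fD}+\frac{C\tau}\theta\,\fD+\tau|\Omega_T|\,\omega(\sigma).
\]

\step{Step 3. Return to the concentrations.}
We let $\sigma\to0$ and then $K\to\infty$. By Fatou's lemma, the last estimate holds for $\Phi_k(c)$ without the term $\omega$. Since $|\Phi(c)-c|\le4\theta|c|$, we arrive at
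\[
 \int_0^{T-\tau}\|c(t{+}\tau)-c(t)\|_{\rmL^1(\Omega)}\dd t\le C\Big(\sqrt{\tau\,\fm\,\fD}+\frac\tau\theta\,\fD+\theta\,\fm\Big).
\]
Minimizing over $\theta\in{]0,\theta_0]}$ proves the estimate. By \eqref{eq:Apriori}, the solutions with $\cE(c_0)+|w|\le E$ are bounded in $\rmL^1(0,T;\rmW^{1,1}(\Omega))$, and their time translates converge uniformly in $\rmL^1(\Omega_T)$. Since $\rmW^{1,1}(\Omega)$ embeds compactly into $\rmL^1(\Omega)$, these two properties imply precompactness, see \cite[Thm.\,3]{Sim87}.
\end{proof}

\subsection{The limit passage}

Since $\chi_L$ is a function of the entropy, its change under the reactions is controlled by $P$. Hence the truncation error does not depend on the rates. We write $\mathcal B_L=\{c\in\bC\mid h(c)\ge\e^L-1\}$.

\begin{lem}[Truncated weak formulation]\label{le:Trunc}
Let $w$ lie in a compact subset of $\bC_+$. There is a constant $C_*$, depending only on this subset, on $\chi$, and on $\DDD$, with the following property. For all rates satisfying the CBC for $w$, all renormalized solutions with $\cE(c_0)<\infty$, all $L\ge1$, and all $\psi\in\rmC^1(\overline{\Omega_T};\R^I)$, we have
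\begin{multline*}
 \bigg|\Big[\int_\Omega\chi_L(c)\,c\cdot\psi\Big]_s^t-\int_s^t\!\!\int_\Omega\chi_L(c)\Big(c\cdot\partial_t\psi-\sum_id_i\nabla c_i\cdot\nabla\psi_i+R(c)\cdot\psi\Big)\bigg|\le\int_s^t\!\!\int_\Omega\mathrm{err},\\
 \text{where }\ \mathrm{err}=\frac{C_*}L\,\mathbf 1_{\mathcal B_L}(c)\,\Big(|\psi|\,\cD+|\nabla\psi|\sqrt{|c|\,\cD}\Big).
\end{multline*}
This holds for $s=0$ as well as for a.a.\ $s>0$, and for a.a.\ $t>s$.
\end{lem}

\begin{proof}
We write $\chi_L=\Theta(h)$, where $(1{+}h)|\Theta'(h)|+(1{+}h)^2|\Theta''(h)|\le C/L$. Since $h$ grows like $|c|\log|c|$, we have
\begin{equation}\label{eq:hGrowth}
 |c|+\sqrt{|c|\,c_j}\,|\mu_j(c)|\le C\big(1+h(c)\big)\qquad\text{on }\bC_+.
\end{equation}
Put $c^\sigma=c+\sigma(1,\dots,1)$. We use \eqref{eq:Renorm} with $f(c)=\Theta(h(c^\sigma))\,c_k$ and $\zeta=\psi_k$. With $h$ and $\mu$ evaluated at $c^\sigma$, the derivatives are
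\begin{align*}
 \partial_if&=\Theta\,\delta_{ik}+c_k\Theta'\mu_i,\\
 \partial_i\partial_jf&=\Theta'\big(\delta_{ik}\mu_j+\delta_{jk}\mu_i+\delta_{ij}c_k/c_i^\sigma\big)+c_k\Theta''\mu_i\mu_j.
\end{align*}
For $\sigma\to0$, the terms without derivatives of $\Theta$ converge to the expression inside the absolute value, after summation over $k$. The remaining terms vanish unless $c^\sigma\in\mathcal B_L$. By \eqref{eq:hGrowth} for $c^\sigma$ and by Lemma \ref{le:CBC}(b), they satisfy
\begin{gather*}
 \sqrt{c_ic_j}\,|\partial_i\partial_jf|\le\frac CL,\qquad\sqrt{c_i}\,|c_k\Theta'\mu_i|\le\frac CL\sqrt{|c|},\\
 |c_k\Theta'\mu\cdot R(c)|\le\frac CL\,P(c^\sigma)+o(1)\le\frac CL\,P(c)+o(1),
\end{gather*}
where $o(1)$ is uniform in $c$. Since $\mathcal B_L$ is closed and $\cD$ is integrable, the assertion follows for $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Limit}]
By Theorem \ref{th:Time}, a subsequence converges to some $c$ in $\rmL^1(\Omega_T)$ and almost everywhere. Then $\sqrt{c_i^\eps}\to\sqrt{c_i}$ strongly and $\nabla\sqrt{c_i^\eps}\rightharpoonup\nabla\sqrt{c_i}$ weakly in $\rmL^2(\Omega_T)$. Statement (b) follows from \eqref{eq:Entropy} by lower semicontinuity. For a fast reaction, Lemma \ref{le:CBC}(c) gives
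\[
 \int_{\Omega_T}\big((c^\eps/w^\eps)^{y_r/2}-(c^\eps/w^\eps)^{y_r'/2}\big)^2\le\frac{\cE_\eps(c_0^\eps)}{\kappa_r^\eps}\to0,
\]
and Fatou's lemma yields (a).

For (c) we apply Lemma \ref{le:Trunc} to $c^\eps$ with $s=0$ and $t\nearrow T$. The fast reactions drop out because $\psi$ takes values in $\Xi$. By \eqref{eq:Apriori}, the error is at most $C_\psi/L$, uniformly in $\eps$. For fixed $L$, the functions $\chi_L^\eps$ converge uniformly and are supported in a common compact set. Hence $\chi_L^\eps(c^\eps)c^\eps$ and the truncated slow reaction terms converge boundedly almost everywhere. The term $\chi_L^\eps(c^\eps)\nabla c_i^\eps=2\chi_L^\eps(c^\eps)\sqrt{c_i^\eps}\,\nabla\sqrt{c_i^\eps}$ is the product of a strongly and a weakly convergent sequence in $\rmL^2$. We obtain
\[
 \bigg|\int_\Omega\chi^0_L(c_0)\,c_0\cdot\psi(0)+\int_{\Omega_T}\!\chi^0_L(c)\Big(c\cdot\partial_t\psi-\sum_id_i\nabla c_i\cdot\nabla\psi_i+R^S(c)\cdot\psi\Big)\bigg|\le\frac{C_\psi}L.
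\]
For $L\to\infty$, all terms except the reaction term converge by dominated convergence. Hence the reaction term converges as well, and (c) follows.
\end{proof}

\subsection{Convergence to classical solutions}\label{su:Classical}

For the initial layer we use the recently proved global attractor theorem: \emph{every positive solution of a complex balanced mass-action ODE converges to the unique positive equilibrium in its stoichiometric class}, see \cite[Thm.\,1.1, Rem.\,3.5]{Ope26} and \cite[Thm.\,D]{Cra26}. It enters only in Step 4 below, and only if $c_0\ne v(0)$.

\begin{proof}[Proof of Theorem \ref{th:Classical}]
We write $c=c^\eps$, $R=R^S+\frac1\eps R^F$, and $P=P^S+\frac1\eps P^F$.

\step{Step 1. Adjusted relative entropy.}
Let $V$ be regular on some time interval, and set $\psi=\mu(V)$ and $\rho=\partial_tV-\DDD\Delta V$. Following \cite{Fis17}, but with the cutoff $\chi_L$, we define
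\[
 H_L=h(c)-\chi_L(c)\,c\cdot\psi+|V|-|w|=H(c|V)+(1{-}\chi_L(c))\,c\cdot\psi.
\]
We fix $L\ge4C_*\sup|\psi|$ so large that $H(c|V)\ge1+|c|+2|c\cdot\psi|$ for $c\in\mathcal B_L$. Then $\frac12H(c|V)\le H_L\le2H(c|V)$ everywhere, and $|c-V|^2\le CH(c|V)$ for $c\notin\mathcal B_L$. In this step, $L$ and $C$ depend on $V$ only through $\sup|\psi|$.

We combine \eqref{eq:Entropy} with Lemma \ref{le:Trunc}, insert $\partial_t\psi_i=d_i(\Delta\psi_i+|\nabla\psi_i|^2)+\rho_i/V_i$, and integrate by parts. This gives $[\int_\Omega H_L]_s^t\le\int_s^t\!\int_\Omega\cA$ with
\begin{align*}
 \cA={}&-\cD+\sum\nolimits_id_i\big((1{+}\chi_L)\nabla c_i\cdot\nabla\psi_i-c_i|\nabla\psi_i|^2\big)\\
 &-\chi_LR(c)\cdot\psi-\rho\cdot\frac{c-V}V+(1{-}\chi_L)\,c\cdot\partial_t\psi+\mathrm{err}.
\end{align*}
On $\mathcal B_L$ we use Young's inequality to absorb the gradients of $c$ and the term $\mathrm{err}$ into $-\cD$. Outside $\mathcal B_L$ the diffusive terms add up to $-\sum_id_i|2\nabla\sqrt{c_i}-\sqrt{c_i}\,\nabla\psi_i|^2\le0$. Hence
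\begin{align}
 \cA&\le C\big(|\nabla\psi|^2+|\rho|+|\partial_t\psi|\big)H(c|V)+|\chi_LR(c)\cdot\psi|&&\text{for }c\in\mathcal B_L,\label{eq:Abad}\\
 \cA&\le-P(c)-R(c)\cdot\psi-\rho\cdot\frac{c-V}V&&\text{for }c\notin\mathcal B_L.\label{eq:Agood}
\end{align}
Finally, for $X\in\{S,F\}$ and $c\notin\mathcal B_L$ we have
\begin{equation}\label{eq:Taylor}
 -P^X(c)-R^X(c)\cdot\psi-R^X(V)\cdot\frac{c-V}V\le C|c-V|^2.
\end{equation}
For $c$ near $V$ this follows by Taylor expansion, because the first two terms equal $R^X(c)\cdot\log(c/V)$. For all other $c\notin\mathcal B_L$, the left-hand side is bounded above since $P^X\ge0$.

\step{Step 2. Comparison with $V=v$.}
Since $v\in\cZ\cap\bC_+$, we have $\psi\in\Xi$ and therefore $R^F(c)\cdot\psi=0$. By \eqref{eq:Limit} there are bounded functions $\beta_r$ with $\rho=R^S(v)+\sum_{r\text{ fast}}\beta_r(y_r'-y_r)$. For fast $r$ and $c\notin\mathcal B_L$, the identity $(v/w)^{y_r}=(v/w)^{y_r'}$ and Lemma \ref{le:CBC}(c) give
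\[
 \Big|(y_r'-y_r)\cdot\frac{c-v}v\Big|\le\big|(c/v)^{y_r'}-(c/v)^{y_r}\big|+C|c-v|^2\le C\sqrt{P^F(c)}+C|c-v|^2.
\]
We use \eqref{eq:Abad}, \eqref{eq:Agood}, estimate \eqref{eq:Taylor} for $X=S$, and $C\sqrt{P^F}-P^F/\eps\le C^2\eps$. Together they show $\cA\le C(H(c|v)+\eps)$. Gronwall's lemma yields
\begin{equation}\label{eq:Gronwall}
 \int_\Omega H\big(c(t)|v(t)\big)\le C\Big(\int_\Omega H\big(c(s)|v(s)\big)+\eps\Big)
\end{equation}
for $s=0$ and a.a.\ $s>0$, and for a.a.\ $t>s$. The constant is independent of $s$ and $\eps$. This settles the case $c_0=v(0)$.

\step{Step 3. The initial layer.}
Let $u(\tau,x)$ solve $\partial_\tau u=R^F(u)$ with $u(0,x)=c_0(x)$. This function is global and positive. It is regular on bounded time intervals, because $u(\tau,\cdot)$ is the composition of $c_0$ with a smooth flow. We fix $\tau>0$ and apply Step 1 to $V(t)=u(t/\eps)$ on $[0,2\eps\tau]$. Here $\rho=\frac1\eps R^F(V)-\DDD\Delta V$, and $\psi$, $\nabla\psi$, $\Delta V$, and $\eps\partial_t\psi$ are bounded independently of $\eps$. Now \eqref{eq:Abad}, \eqref{eq:Agood}, and \eqref{eq:Taylor} for $X=F$ give $\cA\le C_\tau(\frac1\eps H(c|V)+1)$. Since $c(0)=V(0)$, Gronwall's lemma implies
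\[
 \int_\Omega H\big(c(s)|V(s)\big)\le C'_\tau\,\eps\qquad\text{for a.a.\ }s\in[0,2\eps\tau].
\]
We choose $s_\eps\in[\eps\tau,2\eps\tau]$ for which both this estimate and \eqref{eq:Gronwall} hold. In particular, $c(s_\eps)-V(s_\eps)\to0$ in $\rmL^1(\Omega)$.

\step{Step 4. Matching.}
The state $v(0,x)$ is a positive complex balanced equilibrium of $R^F$ in the stoichiometric class of $c_0(x)$. Hence $H(u(\tau,x)|v(0,x))$ is nonincreasing in $\tau$, and it tends to $0$ by the global attractor theorem. The identity $H(c|v)=H(c|V)+H(V|v)+(c-V)\cdot\log(V/v)$ and Step 3 give
\[
 \limsup_{\eps\to0}\int_\Omega H\big(c(s_\eps)|v(s_\eps)\big)\le\int_\Omega H\big(u(\tau)|v(0)\big).
\]
We insert this into \eqref{eq:Gronwall} and let $\tau\to\infty$. The right-hand side tends to $0$ by dominated convergence, which completes the proof.
\end{proof}

\appendix

\section{Elementary properties of complex balanced reactions}\label{se:App}

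\begin{proof}[Proof of Lemma \ref{le:CBC}]
Let $u_y=(c/w)^y$, so that $k_rc^{y_r}=\kappa_ru_{y_r}$.

(a) We have
\[
 R(c)=\int_0^\infty\sum_{r:\ u_{y_r}>s}\kappa_r(y_r'-y_r)\dd s .
\]
For fixed $s$, call $y$ \emph{high} if $u_y>s$ and \emph{low} otherwise. Let $\mathsf D$ be the set of reactions from high to low complexes, and $\mathsf U$ the set of those from low to high complexes. Summing \eqref{eq:CBC} over the high complexes, once with weight $1$ and once with weight $y$, gives
\[
 \sum_{r\in\mathsf D}\kappa_r=\sum_{q\in\mathsf U}\kappa_q=:K\qquad\text{and}\qquad\sum_{y_r\text{ high}}\kappa_ry_r=\sum_{y_r'\text{ high}}\kappa_ry_r'.
\]
Hence the integrand equals $\sum_{\mathsf D}\kappa_ry_r'-\sum_{\mathsf U}\kappa_qy_q'$. This vanishes if $K=0$, and otherwise it equals
\[
 -\frac1K\sum_{r\in\mathsf D}\sum_{q\in\mathsf U}\kappa_r\kappa_q\,(y_q'-y_r').
\]
Here $y_q'$ is high and $y_r'$ is low. Thus $\gamma=y_q'-y_r'\in\Gamma$ satisfies $\gamma\cdot\mu(c)=\log(u_{y_q'}/u_{y_r'})>0$. Integration over $s$ proves (a).

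(b) On bounded sets we have $R(c+\sigma z)=R(c)+O(\sigma)$ and $\mu(c+\sigma z)=O(|\log\sigma|)$. Hence $P(c+\sigma z)=-\mu(c+\sigma z)\cdot R(c)+O(\sigma|\log\sigma|)$. Moreover, $R_i(c)\ge-Cc_i$ on bounded sets. For $c_i>0$ this yields
\[
 -\big(\mu_i(c+\sigma z)-\mu_i(c)\big)R_i(c)\le Cc_i\log(1+2\sigma/c_i)\le2C\sigma.
\]
For $c_i=0$, either $R_i(c)=0$ or $P(c)=\infty$, and there is nothing to prove.

(c) For $c\in\bC_+$, the CBC gives $\sum_r\kappa_r(u_{y_r'}-u_{y_r})=0$, and therefore
\[
 P(c)=\sum_r\kappa_r\Big(u_{y_r}\log\frac{u_{y_r}}{u_{y_r'}}-u_{y_r}+u_{y_r'}\Big)\ge\sum_r\kappa_r\big(\sqrt{u_{y_r}}-\sqrt{u_{y_r'}}\big)^2.
\]
The right-hand side is continuous on $\bC$, so (b) extends the inequality to the boundary.
\end{proof}

\end{document}
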